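# The Kodaira dimension of moduli spaces of polarized Enriques surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine exactly which components of the moduli spaces of polarized and numerically polarized Enriques surfaces are uniruled. The answer depends only on the root system orthogonal to the polarization. Every component of genus at most 42 is uniruled, and this bound is sharp. We compute the Kodaira dimension for 83 of the 87 classes of modular groups that occur. The values are −∞, 0, 1, 2, 4 and 10. For the other four classes we prove that it is at least 2.

## 1. Introduction

Let $(S,H)$ be a complex polarized Enriques surface of genus $g$, so that $H^2=2g-2$. Let $\mathcal E_H$ and $\widehat{\mathcal E}_H$ be the irreducible components containing it in the moduli spaces of polarized and of numerically polarized Enriques surfaces. Both have dimension 10. Dolgachev [Do] posed the problem of finding their Kodaira dimension. The best previous results are the following.

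* Gritsenko and Hulek [GH] identified $\widehat{\mathcal E}_H$ with an open subset of an orthogonal modular variety. They proved $\kappa(\widehat{\mathcal E}_H)=-\infty$ when the modular group has at least 26 classes of reflections, in particular for $g\le17$. They also record Gritsenko's announcement that the space with full level 2 structure, which covers every $\widehat{\mathcal E}_H$, is of general type. We do not use that announcement.
* Ciliberto, Dedieu, Galati and Knutsen [CDGK], extending work of Casnati and Verra, proved that $\mathcal E_H$ is unirational or uniruled if $H$ has a simple isotropic decomposition that has length at most 5 or is 6-symmetric. This covers all $g\le20$.
* Knutsen [Kn] classified the components. Dutour Sikirić and Hulek [DH] showed that the modular groups of the spaces $\widehat{\mathcal E}_H$ form 87 conjugacy classes.

Let $\Delta(H)$ be the Dynkin diagram of the finite root system
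$$\{r\in\operatorname{Num}S:\ r^2=-2,\ r\cdot H=0\}.$$
It can be read off from Knutsen's normal form for isotropic decompositions,
$$H\equiv a_1f_1+\dots+a_7f_7+a_9f_9+a_{10}f_{10}+a_0f_{9,10},$$
where $a_1\ge\dots\ge a_7\ge0$ and $a_9+a_{10}\ge a_0\ge a_9\ge a_{10}$. Here $(f_i)$ is an isotropic 10-sequence and $f_{9,10}=\frac13\sum f_i-f_9-f_{10}$. Take a chain with vertices $1,\dots,9$ labelled
$$a_1-a_2,\ \dots,\ a_6-a_7,\ a_7,\ a_0-a_9,\ a_9-a_{10},$$
and attach to vertex 7 a vertex 0 labelled $a_9+a_{10}-a_0$. This is the diagram $T_{2,3,7}$. The labels are the products of $H$ with the simple roots $f_{i+1}-f_i$ and $f_{9,10}-f_8$, so $\Delta(H)$ is the subdiagram with label zero. Subdiagrams are always full.

**Theorem.** *If $\Delta(H)$ contains $A_4$, $D_4$ or $2A_3$, then $\mathcal E_H$ and $\widehat{\mathcal E}_H$ are uniruled. Otherwise $\Delta(H)$ is one of the 26 diagrams below, and both spaces have the same Kodaira dimension $\kappa$, as indicated.*

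| $\Delta(H)$, with $j\ge 0$ | $\kappa$ |
|---|---|
| $A_3+A_2+jA_1\ (j\le2)$, $\quad A_3+2A_2+jA_1\ (j\le1)$ | $0$ |
| $A_3+3A_1$ | $1$ |
| $A_3+2A_1$ | $2$ |
| $A_3$, $\quad A_3+A_1$ | $4$ |
| $jA_1\ (j\le5)$, $\quad A_2+jA_1\ (j\le4)$, $\quad 2A_2+jA_1\ (j\le1)$ | $10$ |
| $2A_2+2A_1$, $\quad 2A_2+3A_1$, $\quad 3A_2$, $\quad 3A_2+A_1$ | $\ge2$ |

**Corollary.** *Exactly 61 of the 87 classes give uniruled spaces, and all the others have $\kappa\ge0$. Every component of genus $g\le42$ is uniruled. In genus 43 exactly one component is not uniruled. It is given by $H\equiv2(f_1+f_2+f_3)+f_4+\dots+f_7$ and has Kodaira dimension 0.*

The classification of uniruled components is thus complete. I have not determined the exact Kodaira dimension for the four diagrams in the last row. To my knowledge, no component was previously known to have $0\le\kappa<10$, and none with $\Delta(H)\neq\emptyset$ was known to have $\kappa\ge0$.

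The lower bounds come from Borcherds products of weight 6. The upper bounds and uniruledness come from a fibration over the moduli space of marked cubic surfaces, attached to each $A_3$.

## 2. Arithmetic quotients

Root lattices are negative definite. Put $M=U\oplus E_8\cong\operatorname{Num}S$ and $N=U\oplus M(2)$, and let $\mathcal D$ be the period domain of $N$. The discriminant group
$$V=N^\vee/N=M/2M$$
carries the split quadratic form $q(x)=x^2/2\bmod2$. The map $O^+(N)\to O(V)$ is surjective, and its kernel $\Gamma_0$ contains $-1$.

A *root of $V$* is a vector $\alpha$ with $q(\alpha)=1$. Let $\mathcal H_\alpha\subset\mathcal D$ be the union of the hyperplanes $r^\perp$, where $r\in2N^\vee$, $r^2=-4$ and $r/2$ has class $\alpha$. The reflection $s_r$ acts on $V$ as the transvection $t_\alpha$. For a set $B$ of roots put $\mathcal H_B=\sum_{\alpha\in B}\mathcal H_\alpha$. Let $\mathcal H_{-2}$ be the union of the hyperplanes orthogonal to $(-2)$-vectors of $N$.

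A *system of type $\Delta$* is the image $R\subset V$ of the roots of $\Delta$ under an injective isometry $\mathbb Z\Delta/2\mathbb Z\Delta\to V$. By Witt's theorem it is unique up to $O(V)$, so we may always choose a convenient model. Let $\Gamma_R\subset O^+(N)$ be the preimage of $\langle t_\alpha:\alpha\in R\rangle$, and put $X_R=\Gamma_R\backslash\mathcal D$. If $R\subset R'$, then $X_R\to X_{R'}$ is finite, so $\kappa(X_R)\ge\kappa(X_{R'})$.

The group $O^+(M)$ is the Coxeter group of $T_{2,3,7}$, whose simple roots form a basis of $M$. The stabilizer of $H$ is therefore the Weyl group of $\Delta(H)$. By [GH, §3], $\widehat{\mathcal E}_H$ is open in $X_R$, where $R$ has type $\Delta(H)$.

**Lemma 2.1.** *If all components of $R$ have type $A$, the ramification divisor of $\mathcal D\to X_R$ is $\mathcal H_{-2}+\mathcal H_R$.*

*Proof.* Divisorial ramification comes from reflections [GHS1, Thm. 2.1]. Since $N$ is 2-elementary, every mirror belongs to $\mathcal H_{-2}$ or to some $\mathcal H_\alpha$. By the cycle decomposition, each element $w$ of the Weyl group acts on $V$ as a product of $k$ transvections in linearly independent elements of $R$. Then $w-1$ has rank $k$. So $w$ is a transvection only if $w=t_\alpha$ with $\alpha\in R$. ∎

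**Proposition 2.2.** *The space $\mathcal E_H$ is birational to $\Gamma_H\backslash\mathcal D$, where $\Gamma_H\subset\Gamma_R$ has index at most 2 and contains the reflections in all components of $\mathcal H_{-2}+\mathcal H_R$.*

*Proof.* We realize Allcock's period lattice [Al] as twisted cohomology. Let $\mathbb Z_-$ be the sign local system of the K3 cover of $S$, and put $I=H^2(S,\mathbb Z_-)$. We have
$$H^3(S,\mathbb Z_-)=H_1(S,\mathbb Z_-)=H_1(\mathbb Z/2,\mathbb Z_-)=0.$$
Hence $I$ is torsion-free and unimodular, and $I/2I=H^2(S,\mathbb F_2)\supset\operatorname{Pic}S/2$. The characteristic element of $I/2I$ is $\bar K_S\ne0$, so $I$ is odd.

Pullback embeds $I(2)$ in $N$ with index 2, and the image contains $2N^\vee$ by duality. Let $e,e'$ be a hyperbolic basis of the first summand $U$. Oddness forces the image to be
$$\{me+ne'+x:\ m\equiv n\bmod2,\ x\in M(2)\}.$$
This lattice is $O(N)$-invariant and contains all $(-2)$-vectors of $N$.

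The period points of marked unnodal surfaces form a connected open subset of $\mathcal D$. On it the pair $\{\bar H,\bar H+\bar K_S\}\subset I/2I$ is locally constant, hence constant. By the Torelli theorem, the elements of $\Gamma_R$ are exactly those induced by isomorphisms of numerically polarized surfaces. So $\Gamma_R$ permutes this pair. The isomorphisms preserving $H$ give the stabilizer $\Gamma_H$ of $\bar H$. This proves the first assertion.

A $(-2)$-vector of $N$ has norm $-1$ in $I$, so its reflection is trivial on $I/2I$. A vector $r$ defining a component of $\mathcal H_R$ has norm $-2$ in $I$, and $s_r\bar H-\bar H\in\{0,\bar r\}$. Characteristic vectors of $I$ have norm congruent to $2-10\equiv0$ modulo 8. Thus $\bar r\ne\bar K_S$, and $s_r$ fixes $\bar H$. ∎

## 3. Borcherds products

A *modular form* is a holomorphic modular form for some finite index subgroup of $O^+(N)$. All characters of these groups have finite order.

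Call a set $B$ of roots of $V$ *admissible* if, for every root $\beta$,
$$\sum_{\alpha\in B}(-1)^{(\alpha,\beta)}=\begin{cases}16&\beta\in B,\\0&\beta\notin B.\end{cases}$$

**Lemma 3.1.** *If $B$ is admissible, there is a modular form $F_B$ for $\Gamma_0$, with a character, of weight $|B|/4$ and with divisor $\mathcal H_B$.*

*Proof.* Let $m\in\mathbb C[V]$ be the indicator function of $B$. In the Weil representation, $\tau\mapsto\tau+1$ acts by $(-1)^q$, and $\tau\mapsto-1/\tau$ acts by the normalized Fourier transform $\mathcal F$. Admissibility says that $\mathcal Fm=(m+n)/2$ with $n$ supported on $\{q=0\}$. Here $n(0)=|B|/16$. Since $\mathcal F^2=1$, we get $\mathcal Fn=(3m-n)/2$.

The transformation laws of the theta constants and the identity $\theta_3^4=\theta_2^4+\theta_4^4$ now show that
$$\frac{(\theta_3^4+\theta_4^4)\,m+\theta_2^4\,n}{2\eta^{12}}=e^{-\pi i\tau}m+8n+\cdots$$
is modular of weight $-4$. Its Borcherds lift [B2, Thm. 13.3] has divisor $\mathcal H_B$ and weight $4n(0)$. ∎

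We use three kinds of admissible set. Let $v\ne0$ satisfy $q(v)=0$.

**(a) 24-sets, of weight 6.** Decompose $v^\perp/v$ orthogonally into four anisotropic planes. Let $B\subset v^\perp$ be the preimage of their twelve nonzero vectors. We call $B$ a *24-set with radical $v$*.

The sum above vanishes if $(\beta,v)=1$. Otherwise $\beta$ has $k=1$ or $k=3$ nonzero components, and the sum is $2(12-4k)$. So $B$ is admissible.

Any two orthogonal anisotropic planes in $v^\perp/v$ determine a 24-set. Indeed, their orthogonal complement has exactly six roots, and these form two more planes.

**(b) Kondō's forms [Ko], of weight 4.** Take the 16 odd sums of five independent, pairwise orthogonal roots. The even sums form a totally isotropic space $V_0$. The sum above vanishes unless $\beta\in V_0^\perp$, and the hyperbolic plane $V_0^\perp/V_0$ has only one root. So this set is admissible.

**(c) Weights 60 and 64.** The 240 roots orthogonal to $v$ form an admissible set, and so do the other 256 roots. This follows from the Gauss sum
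$$\sum_{q(\alpha)=1}(-1)^{(\alpha,x)}=-16(-1)^{q(x)}\qquad(x\ne0).$$

At the *standard cusp* $e\in U$, the domain $\mathcal D$ is a tube domain in $M\otimes\mathbb C$, with translation lattice $M$. A root $r\in M$ gives the components $(r,Z)\in\mathbb Z$ of $\mathcal H_{\bar r}$. For a form $G=\sum c(\xi)e^{2\pi i(\xi,Z)}$ and $y$ in the closed positive cone, put
$$\nu_G(y)=\inf\{(\xi,y):c(\xi)\ne0\}.$$
This function is superadditive. The product expansion [B2, Thm. 13.3(5)] gives:

**(W)** The function $\nu_{F_B}$ is piecewise linear, with walls $r^\perp$ for the roots $r\in M$ with $\bar r\in B$. On each chamber it is the exponent of the leading monomial of $F_B$. Near a general point of a wall $r^\perp$, the function $2\nu_{F_B}(y)+|(r,y)|$ is linear.

For isotropic $f$ and $x\perp f$, write $t(f,x)$ for the Eichler transvection
$$Z\mapsto Z+(Z,f)x-(Z,x)f-\tfrac12x^2(Z,f)f.$$

**Lemma 3.2.** *Let $f\in M$ be a primitive isotropic vector in the closed positive cone, and let $r\in f^\perp$ be a root. Lift each root $\alpha\in\bar f^\perp$ to a root $r_\alpha\in f^\perp$. If a nonzero form $G$ for $\Gamma_0$, with a character, vanishes to order at least $m_\alpha$ along $\mathcal H_\alpha$, then*
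$$4\nu_G(f)\ge\sum_{\alpha\perp\bar f}m_\alpha(r_\alpha,r)^2.$$
*Equality holds when $G=F_B$ and $m$ is the indicator function of $B$.*

*Proof.* The lifts exist because $f^\perp/f\cong E_8$. Replacing $G$ by a power, assume that the character is trivial. Let $G_0$ be the sum of the Fourier terms with $(\xi,f)=\nu:=\nu_G(f)$. It is holomorphic wherever $\tau=(Z,f)$ has positive imaginary part. It vanishes to order at least $m_\alpha$ along $(r_\alpha,Z)\in\mathbb Z+2\tau\mathbb Z$. For $F_B$, the product expansion shows that these zeros are exactly its divisor.

Fix a general $Z$ and put $\theta(s)=G_0(Z+sr)$. Then $\theta(s+1)=\theta(s)$. Invariance under $t(f,2r)\in\Gamma_0$ gives
$$\theta(s+2\tau)=\text{const}\cdot e^{-8\pi i\nu s}\theta(s).$$
So $\theta$ has $4\nu$ zeros modulo $\mathbb Z+2\tau\mathbb Z$. The hyperplanes belonging to $\alpha$ account for $m_\alpha(r_\alpha,r)^2$ of them. ∎

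## 4. Pluricanonical forms

Let $\mathcal P_k(R)$ be the space of modular forms of weight $6k$ that vanish to order at least $k$ along $\mathcal H_R$. Let $\kappa(R)$ be the transcendence degree of the field generated by ratios of elements of the same $\mathcal P_k(R)$. Put $\kappa(R)=-\infty$ if these spaces vanish for all $k>0$. Note that $F_B\in\mathcal P_1(R)$ for every 24-set $B\supset R$.

Let $\Phi$ be Borcherds' form of weight 4 for $O^+(N)$, with divisor $\mathcal H_{-2}$ [B1].

**Proposition 4.1.** *Suppose that all components of $R$ have type $A$ and that $R$ contains an $A_2$. Then*
$$\kappa(X_R)=\kappa(\Gamma_H\backslash\mathcal D)=\kappa(R).$$

*Proof.* A $k$-canonical form on $\Gamma_H\backslash\mathcal D$ pulls back to $G'(dZ)^k$. Here $G'$ has weight $10k$ and vanishes to order at least $k$ along the ramification divisor. By Proposition 2.2, $G'/\Phi^k\in\mathcal P_k(R)$. Thus
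$$\kappa(X_R)\le\kappa(\Gamma_H\backslash\mathcal D)\le\kappa(R).$$

The ring $\bigoplus\mathcal P_k(R)$ is integral over its $\Gamma_R$-invariants. So let $G\in\mathcal P_k(R)$ be invariant, with $k$ sufficiently divisible. It suffices to extend $\Phi^kG(dZ)^k$ to a smooth projective model of $X_R$. By Lemma 2.1 it is regular on the smooth locus of $X_R$.

Since $\dim X_R\ge9$, there is a projective toroidal compactification with canonical singularities ([GHS1, Thm. 2.1], [Ma1, Appendix]). Since $-1\in\Gamma_R$, no boundary divisor is a branch divisor [Ma2]. It remains to show that $\Phi^kG$ has order at least $k$ along every boundary divisor. These divisors correspond to rational rays at the 0-dimensional cusps, with isotropic rays accounting for the 1-dimensional cusps. Up to $O^+(N)$ there are two 0-dimensional cusps, of divisibility 1 and 2 (see [Al]).

*Divisibility 1.* After conjugating $R$, this is the standard cusp. Let $f\in M$ be a primitive isotropic vector in the closed positive cone. The three roots of an $A_2$ in $V$ have sum zero, so one of them, say $\alpha\in R$, is orthogonal to $\bar f$. Lemma 3.2 with $r=r_\alpha$ gives $\nu_G(f)\ge k$. Every nonzero $y\in M$ in the closed positive cone is a sum of such vectors $f$ [CDGK, Cor. 4.6]. Hence $\nu_G(y)\ge k$.

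*Divisibility 2.* Write $N=U(2)\oplus K$ with $K=U\oplus E_8(2)$. The translation lattice is contained in $K^\vee$. By the denominator formula of [B1], the Fourier exponents of $\Phi$ are positive integer multiples of isotropic vectors $\rho\in K$ of divisibility 1. So $\Phi$ has order at least 1 along every ray except those spanned by such a $\rho$. For those rays, the corresponding isotropic plane contains $\rho$. The divisor therefore also appears at a cusp of divisibility 1, and has already been treated. ∎

## 5. The fibration over marked cubic surfaces

Fix a system $\Theta$ of type $A_3$, and let $v$ generate the radical of its span. Write $M=\langle f,f'\rangle\oplus E_8$, with $f,f'$ a hyperbolic basis and $\bar f=v$. The overlattice of $N$ defined by $v$ is
$$L=U\oplus U\oplus E_8(2),\qquad L^\vee/L=v^\perp/v=E_8/2E_8.$$
The set $\Theta$ is the preimage of the roots of an $A_2\subset E_8$. Let $E_6$ be the orthogonal complement of this $A_2$.

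A root $\alpha$ of $E_8$ has two lifts to $v^\perp$. Let $\mathcal G_\alpha$ be the sum of the two corresponding divisors $\mathcal H$. It consists of the hyperplanes $r^\perp$ with $r\in 2L^\vee$, $r^2=-4$ and $r/2$ of class $\alpha$.

Let $\Gamma_L\supset\Gamma_0$ be the kernel of $O^+(L)\to O(L^\vee/L)$. Let $W_L\subset\Gamma_L$ be the normal subgroup generated by reflections in $(-2)$-vectors. Put $\Gamma'=\Gamma_L\cdot W(A_2)$.

**Lemma 5.1.** *The group $\Gamma_L$ is transitive on the $(-2)$-vectors of $L$. The group $W_L$ is transitive on the components of each $\mathcal G_\alpha$.*

*Proof.* Write $L=\langle e,e'\rangle\oplus L_1$ and $L_1=\langle e_1,e_1'\rangle\oplus E_8(2)$. By Eichler's criterion [GHS2, Prop. 3.3], the group generated by all $t(e,x)$ and $t(e',x)$, with $x\in L_1$, is transitive on primitive vectors of given norm and discriminant class. All $(-2)$-vectors of $L$ have divisibility 1, which gives the first claim.

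If $x^2=-2$, these transvections are products of two $(-2)$-reflections. The lattice $L_1$ is generated by $e_1$ and its $(-2)$-vectors. So modulo $W_L$ the group is generated by $t(e,e_1)$ and $t(e',e_1)$. Both fix $\alpha\in E_8(2)$, which gives the second claim. ∎

For six points $p_i\in\mathbb P^2$, write $[ijk]$ for the determinant of three of them. Let $Q$ be the determinant, of degree 2 in each point, that vanishes when all six lie on a conic. Let $P\subset(\mathbb P^2)^6/\!/SL_3$ be the open set where the points are distinct and at most one of these 21 determinants vanishes. Its complement has codimension at least 2.

We name the 36 pairs of roots of $E_6$ by the symbols $ij$, $ijk$ and $Q$. They define valuations $\operatorname{ord}_\alpha$: the multiplicities along $p_i=p_j$, along $[ijk]=0$ and along $Q=0$. The Cremona action of $W(E_6)$ on $\mathbb C(P)$ permutes these valuations as it permutes the roots (see [DO]).

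Let $Y_p$ be the blow-up of the plane at $p\in P$. Let $T\to P$ parametrize unordered pairs $C,C'\in|-K_{Y_p}|$ such that $C+C'$ is reduced with simple singularities. This map is smooth and surjective, with irreducible fibres.

**Proposition 5.2.** *The period map identifies $T$ with an open subset of $\Gamma'\backslash\mathcal D$. Let $\mathcal D_T\subset\mathcal D$ be its preimage and $\mu:\mathcal D_T\to P$ the projection. For each root $\alpha$ of $E_6$:*

1. *$\mathcal G_\alpha\cap\mathcal D_T$ is the preimage of the locus where $\pm\alpha$ is effective on $Y_p$. In particular, it is empty for $\alpha=ij$.*
2. *For $g\in\mathbb C(P)$, the order of $\mu^*g$ along each component of $\mathcal G_\alpha$ is $\operatorname{ord}_\alpha g$.*

*Proof.* The resolved double cover $\pi$ of $Y_p$ branched along $C+C'$ is a K3 surface, with quasi-polarization $\pi^*(-K)$ of degree 6. This defines a morphism from $T$ to the moduli space $\mathcal F_6$ of such surfaces. It is quasi-finite, because a quasi-polarized K3 surface has finitely many automorphisms, and the quotient has finitely many markings.

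At a general point of $T$, blow up the three points of $C\cap C'$. The K3 surface is then the double cover of a rational elliptic surface, branched along two fibres. Its invariant lattice is $U\oplus E_8(2)$, with orthogonal complement $L$. Reordering the three points acts through $W(A_2)$. We obtain a rational map $T\dashrightarrow\Gamma'\backslash\mathcal D$. It is birational by the Torelli theorem, since the invariant lattice determines the involution and both spaces have dimension 10.

The map $\Gamma'\backslash\mathcal D\to\mathcal F_6$ is finite and $T$ is normal. So our rational map is a quasi-finite morphism. By Zariski's main theorem it is an open immersion.

Suppose the period lies on a component $r^\perp$ of $\mathcal G_\alpha$. Then $\delta=(r+\pi^*\alpha)/2$ is an algebraic class of square $-2$, with $\pi_*\delta=\alpha$. So one of $\pm\alpha$ is effective. Conversely, a $(-2)$-curve of class $\pm\alpha$ is disjoint from a general $C+C'$. It splits as $\delta+\delta'$, and $r=\delta-\delta'$ defines a component of $\mathcal G_\alpha$. This proves (1).

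Since $s_r\notin\Gamma'$, the map $\mathcal D_T\to T$ is generically unramified along $\mathcal G_\alpha$. This proves (2) for $ijk$ and $Q$. The case $ij$ follows by $W(E_6)$-equivariance. ∎

For $\Gamma\subset\Gamma'$ of finite index, put $T_\Gamma=\Gamma\backslash\mathcal D_T$. It is finite over $T$.

Suppose $Y_p$ is a smooth cubic surface. A pair can lie outside $T_p$ only if $C=C'$, or both curves are singular, or one is singular and they meet non-transversally. Each condition has codimension at least 2 in $\operatorname{Sym}^2\mathbb P^3$. Hence each component of a general fibre of $T_\Gamma\to P$ has a normal projective compactification with boundary of codimension at least 2. Plurisubharmonic (psh) functions extend across such a boundary, by the theorem of Grauert and Remmert. Therefore:

**(F)** Each component of a general fibre of $T_\Gamma\to P$ contains complete curves. Every holomorphic or psh function on it is constant.

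**Lemma 5.3.** *A modular function with poles only on $\bigcup_{\alpha\in E_6}\mathcal G_\alpha$ is algebraic over $\mathbb C(P)$. Every modular function algebraic over $\mathbb C(P)$ is $W_L$-invariant.*

*Proof.* The first claim follows from (F) and Proposition 5.2(1).

A form of positive weight has a zero on every complete curve. Applying this to $\Phi$ and using (F), we see that some $(-2)$-hyperplane dominates $P$. By Lemma 5.1, every $(-2)$-hyperplane of $L$ does.

A nonzero function algebraic over $\mathbb C(P)$ has order zero along such a hyperplane. Let $s$ be the reflection in it, and let $g$ be algebraic over $\mathbb C(P)$. Then $g-s^*g$ is algebraic over $\mathbb C(P)$ and vanishes on the hyperplane. So it is zero. ∎

**Lemma 5.4.** *If a root $\beta\notin\Theta$ is not orthogonal to $\Theta$, then some component of $\mathcal H_\beta$ dominates $P$.*

*Proof.* There are two kinds of such roots: those with $(\beta,v)=1$, and the lifts of roots of $E_8$ outside $A_2\cup E_6$. Consider the subgroup of $O^+(M)$ generated by $W(A_2)\times W(E_6)$ and the $t(f,x)$ with $x\in E_8$. It is transitive on each kind. It lies in $\Gamma'\cdot W(E_6)$, so it preserves $\mathbb C(P)$. It therefore suffices to find one dominating hyperplane of each kind.

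Let $F_{60}$ and $F_{64}$ be the forms of §3(c), and let $B\supset\Theta$ be a 24-set with radical $v$. Both $F_{64}$ and $F_{60}/F_B$ have positive weight, so by (F) both have zeros in a general fibre. The zeros of $F_{64}$ are of the first kind. By Proposition 5.2(1), the zeros of $F_{60}/F_B$ in a general fibre are of the second kind. ∎

## 6. Diagrams containing $A_3$

For a partition $\{i,j,k\}\cup\{l,m,n\}$ of $\{1,\dots,6\}$, let $B_{ijk}$ be the 24-set consisting of $\Theta$ and both lifts of the roots
$$\{ij,ik,jk\},\qquad\{lm,ln,mn\},\qquad\{ijk,lmn,Q\}.$$
In this section put $B=B_{123}$. It contains a system of type $A_3+2A_2+A_1$.

**Proposition 6.1.** *For $R$ of type $A_3$, $A_3+A_1$, $A_3+2A_1$, $A_3+3A_1$ we have $\kappa(R)=4,4,2,1$ respectively. For types between $A_3+A_2$ and $A_3+2A_2+A_1$ we have $\kappa(R)=0$.*

*Proof.* Write $R=\Theta\cup R'$, and identify $R'$ with its image in $E_6$. For $G\in\mathcal P_k(R)$ put $g=G/F_B^k$. By Lemma 5.3, $g$ is algebraic over $\mathbb C(P)$. So $\kappa(R)\le4$.

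By Lemmas 5.1 and 5.3, $g$ has the same order along all components of $\mathcal G_\alpha$. For $\alpha\in E_6$ this order is therefore at least
$$k\bigl(1_{R'}(\alpha)-1_B(\alpha)\bigr),$$
and $g$ has no other poles. Let $g_j\in\mathbb C(P)$ be the $j$-th elementary symmetric function of the $\Gamma'$-conjugates of $g$. It satisfies the same bounds with $n=jk$ in place of $k$.

Suppose $Q\in R'$. By Proposition 5.2,
$$\gamma=g_j\cdot([123][456])^n$$
is a polynomial of degree $n$ in each point, and $\operatorname{ord}_\alpha\gamma\ge n$ for $\alpha\in R'\setminus\{Q\}$. If $\operatorname{ord}_{12}\gamma\ge n$, then $\gamma$ is invariant under $p_2\mapsto p_2+tp_1$ and under $p_1\mapsto p_1+tp_2$. In that case $g_j$ depends on $p_1,p_2$ only through the line joining them. We now choose models for $R'$.

* Type $2A_1$: take $R'=\{Q,12\}$. Then $g_j$ is a function of a line and four points. These have two moduli, so $\kappa(R)\le2$.
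* Type $3A_1$: take $R'=\{Q,12,34\}$. Then $g_j$ is a function of two lines and two points. These have one modulus, a cross-ratio, so $\kappa(R)\le1$.
* Type $A_2$: take $R'=\{Q,123,456\}$. Then $g_j$ is constant, so $\kappa(R)\le0$.

For the lower bounds, note that $F_{B_{ijk}}/F_B$ has a $\Gamma'$-invariant divisor. So a power of it is $\Gamma'$-invariant. Regular functions on $T$ are constant, and comparing divisors gives
$$\frac{F_{B_{ijk}}}{F_B}=\text{const}\cdot\mu^*\frac{[ijk][lmn]}{[123][456]}.$$

For $R'=\{Q\}$, all ten sets $B_{ijk}$ contain $R$. The ten products $[ijk][lmn]$ define Coble's double cover of $\mathbb P^4$ [DO], so $\kappa(R)\ge4$. The same bound follows for $R'=\emptyset$.

For $R'=\{Q,12\}$, the four products $[12k][lmn]$ determine the line $p_1p_2$ in the frame $p_3,\dots,p_6$. So $\kappa(R)\ge2$. For $R'=\{Q,12,34\}$, the ratio of $[125][346]$ and $[126][345]$ is nonconstant, so $\kappa(R)\ge1$. Finally, $F_B$ gives $\kappa(R)\ge0$ for $A_3+2A_2+A_1$ and its subdiagrams. ∎

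**Proposition 6.2.** *If $\Delta(H)$ contains $A_4$, $D_4$ or $2A_3$, then $\Gamma_H\backslash\mathcal D$ is uniruled.*

*Proof.* Choose $\Theta\subset R$ inside the given subdiagram. For $2A_3$, arrange that the second $A_3$ lifts the subsystem $\{123,456,Q,34,124,356\}$. In each case $R\not\subset B$.

Suppose that $\Gamma_H\backslash\mathcal D$ is not uniruled. By [BDPP], the canonical bundle of a smooth projective model is pseudoeffective. It therefore has a singular metric with psh local weights. Pull this metric back to $\mathcal D$ and put
$$\psi=-\log\|\Phi F_B\,dZ\|.$$
This function is invariant under a normal subgroup $\Gamma\subset\Gamma'$ of finite index.

Outside a set of codimension 2, it is locally a psh function plus $\log|J/(\Phi F_B)|$, where $J$ is the Jacobian of the quotient map. By Proposition 2.2, $J$ vanishes on $\mathcal H_{-2}+\mathcal H_R$. Hence $\psi$ is psh on $\mathcal D\setminus\mathcal H_{B\setminus R}$. It equals $-\infty$ along $\mathcal H_{R\setminus B}$, but is not identically $-\infty$. By (F), it is constant on the components of the general fibres over $P$.

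*The cases $A_4$ and $D_4$.* There is a root $\beta\in R\setminus\Theta$ that is not orthogonal to $\Theta$. It does not lie in $B$. By Lemma 5.4, $\psi=-\infty$ on an open set, which is a contradiction.

*The case $2A_3$.* Let $P'$ be the normalization of $P$ in the algebraic closure of $\mathbb C(P)$ inside $\mathbb C(T_\Gamma)$. It is a Galois cover of $P$, whose group is a quotient of $\Gamma'$. So $T_\Gamma\to P'$ is surjective. It is equidimensional, hence open, and its general fibre is irreducible. Thus $\psi$ descends to a psh function $\psi'$ on a dense Zariski open subset of $P'$.

By Proposition 5.2(1), $\mathcal H_{B\setminus R}\cap\mathcal D_T$ is contained in $\mathcal G_{123}\cup\mathcal G_{456}\cup\mathcal G_Q$. By Lemmas 5.1 and 5.3, all components of any one of these three divisors have the same image in $P'$. Each of the three has a component in $\mathcal H_R$. So the image of $\mathcal D_T\setminus\mathcal H_{B\setminus R}$ contains the generic point of every divisor of $P'$.

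By openness, $\psi'$ is locally bounded above outside a set of codimension 2. Now $P'$ has a normal projective compactification with boundary of codimension at least 2. The function $\psi'$ extends to a psh function on it, and is therefore constant. This contradicts $R\not\subset B$. ∎

## 7. Diagrams without $A_3$

**Proposition 7.1.** *For $R$ of type $A_2+4A_1$ we have $\kappa(R)=10$.*

*Proof.* Let $R$ consist of the three nonzero vectors $a$ of a plane $\mathcal A$ and the roots $x_1,\dots,x_4$. Put $v=x_1+\dots+x_4$. Let $\Sigma$ be the set of roots $\alpha\notin R$ such that some nonzero element of $\mathcal P_1(R)$ vanishes on $\mathcal H_\alpha$.

Say that a root $y\perp\mathcal A$ has *pattern $ij$* if $(y,x_n)=1$ exactly for $n=i,j$. Such roots exist for all $i\neq j$. For any such $y$, the planes $\mathcal A$ and $\langle x_i,y\rangle$ determine a 24-set with radical $x_i+x_j$, and this set contains $R$. Therefore $\Sigma$ contains all roots with a pattern $ij$, all $a+x_i+x_j$, and all $x_i+x_j+x_k$, with distinct indices. Fix one of these 24-sets and call it $B_0$.

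For each $i$, choose $j\ne i$ and a root $y$ of pattern $ij$. Let $B_i$ be the 24-set with radical $v$ determined by $\mathcal A$ and $\langle x_j,y\rangle$. Its three planes other than $\mathcal A$ each contain one $x_n$ with $n\ne i$. So $B_i\cap R=R\setminus\{x_i\}$. Every other element of $B_i$ is either on the list above or of the form $a+v$.

We claim that $a+v\in\Sigma$ as well. Let $s$ be the reflection in a component of $\mathcal H_{x_i}$. Put $F=F_{B_i}$ and $F'=s^*F$. The divisor of $F'$ belongs to the 24-set $t_{x_i}B_i\ne B_i$, which also contains $R\setminus\{x_i\}$ and all $a+v$.

Apply §5 with $\Theta=\{a,a+v:0\ne a\in\mathcal A\}$. By Lemma 5.3, $F'/F$ is $W_L$-invariant. It equals 1 on the mirror of $s$, and hence on all of $\mathcal H_{x_i}$ by Lemma 5.1. So $F'-F$ is a nonzero element of $\mathcal P_1(R)$ that vanishes on each $\mathcal H_{a+v}$. This proves the claim.

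Let $K_a$ be the set of odd sums of $a,x_1,\dots,x_4$, as in §3(b). Consider
$$\Psi=F_{B_0}^{-9}\prod_aF_{K_a}\prod_{i=1}^4F_{B_i}^2.$$
Its weight is $-54+12+48=6$. Its order along $\mathcal H_a$ is $-9+1+8=0$, and its order along $\mathcal H_{x_i}$ is $-9+3+6=0$. So its divisor is supported on $\mathcal H_\Sigma$.

By the definition of $\Sigma$, there is a nonzero $G$ in some $\mathcal P_k(R)$ such that $G/\Psi$ is holomorphic. We finish as in the low weight trick of [GHS1]. For every modular form $G'$ of weight $6j$, the product $(G/\Psi)^jG'$ lies in $\mathcal P_{jk}(R)$. Hence $\kappa(R)=10$. ∎

For the remaining cases write $V=\mathcal A\perp\mathcal B\perp\mathcal C$, where $\mathcal A$ and $\mathcal B$ are anisotropic planes. We model $\mathcal C$ as the space of even subsets of $\{1,\dots,8\}$ modulo complementation, with $q(I)=|I|/2$. Fix nonzero vectors $a\in\mathcal A$ and $b\in\mathcal B$.

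For $i<j\le6$ put $v_{ij}=\{i,j,7,8\}$. Let $B_{ij}$ be the 24-set with radical $v_{ij}$ determined by $\mathcal A$ and $\mathcal B$. It consists of

* the vectors $c$ and $c+v_{ij}$, for $0\ne c\in\mathcal A\cup\mathcal B$;
* the twelve pairs contained in $v_{ij}$ or in its complement.

Write $F_{ij}=F_{B_{ij}}$ and $\nu_{ij}=\nu_{F_{ij}}$.

**Proposition 7.2.** *For $R$ of type $2A_2+A_1$ we have $\kappa(R)=10$.*

*Proof.* Let $R$ consist of the roots of $\mathcal A$ and $\mathcal B$ and the pair $\{7,8\}$. All fifteen forms $F_{ij}$ lie in $\mathcal P_1(R)$. By (W), it suffices to find a chamber on which the differences of the $\nu_{ij}$ span a space of dimension 10. Indeed, ratios with linearly independent leading exponents are algebraically independent.

*Coordinates.* Write $M=\langle f,f'\rangle\oplus E_8$ and $y=xf+hf'+\zeta$. Choose $D_6+2A_1\subset E_8$. View its roots as linear forms in $\zeta$, namely $\pm z_m\pm z_n$ for $m<n\le 6$, together with $\pm s$ and $\pm t$.

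Let $\{i,i',i''\}=\{1,2,3\}$ and $\{j,j',j''\}=\{4,5,6\}$. Put $u=a+b+\{1,2,3,7\}$, and assign classes in $V$ by $f\mapsto u$ and
$$\begin{aligned}
z_i-z_{i'}&\mapsto\{i,i'\},& z_j-z_{j'}&\mapsto\{j,j'\},& z_i-z_j&\mapsto a+v_{ij},\\
z_i+z_{i'}&\mapsto\{i'',7\},& z_j+z_{j'}&\mapsto\{j'',8\},& z_i+z_j&\mapsto b+v_{ij}+u.
\end{aligned}$$
A check on the simple roots shows that this is an injective isometry modulo 2. By Witt's theorem we may assume that it is the reduction map. The roots $s$ and $t$ are congruent modulo 2 to $(z_1\mp z_4)+(z_2-z_5)+(z_3-z_6)$. So their classes are $a$ and $b+u$.

Take $x$ large compared with $h>0$ and $\zeta$. Then the only walls are $(r,\zeta)+nh=0$, where $r$ is a root of $E_8$ and $n\in\mathbb Z$. Such a wall has class $\bar r+nu$.

*Seven differences.* For $i\le3<j$, the set $B_{ij}\cap u^\perp$ consists of
$$a,\quad b,\quad a+v_{ij},\quad b+v_{ij},\quad\{i',i''\},\quad\{i,7\},\quad\{j',j''\},\quad\{j,8\}.$$
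On the region where all $|z_n|<h$, put
$$\phi_{ij}=|z_i-z_j|+2\max(|z_i+z_j|,h)+2\max(|z_{i'}|,|z_{i''}|)+2\max(|z_{j'}|,|z_{j''}|).$$
By (W), the nine functions $2\nu_{ij}+\phi_{ij}$ bend only along the common walls of $a$ and $b$. They are even in $\zeta$, since $-1_{E_8}\in\Gamma_0$. So they do not depend on the $z_n$. The group $S_3\times S_3\subset W(D_6)$ permutes them transitively and fixes $x,h,s,t$. Hence all nine functions are equal.

Work near $h=10$ and $(z_1,\dots,z_6)=(3,-2,9,-3,2,-9)$. After subtracting the common term $2h+2z_3-2z_6$, we have
$$\begin{aligned}
\phi_{14}&=z_1-z_4,&\phi_{34}&=2z_1-z_3-z_4,\\
\phi_{15}&=z_1-z_5,&\phi_{35}&=2z_1+z_3+z_5-2h,\\
\phi_{24}&=z_2-z_4,&\phi_{16}&=z_1-2z_4+z_6,\\
\phi_{25}&=z_5-z_2,&\phi_{26}&=-z_2-2z_4-z_6-2h.
\end{aligned}$$
Suppose these eight linear forms take the same value. The left column gives $z_1=z_2=z_4=z_5=c$, and the common value is 0. The right column then gives $z_3=z_6=c$ and $h=2c=-2c$. So all seven variables vanish. We obtain seven independent differences of the $\nu_{ij}$, involving only $z$ and $h$.

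*Three more differences.* Lemma 3.2, applied to the root $s$, gives
$$\nu_{14}(f)=1,\qquad\nu_{12}(f)=\nu_{13}(f)=\nu_{23}(f)=\tfrac{4+1+1}{4}=\tfrac32.$$
So $\nu_{23}-\nu_{14}$ involves $x$, while $\nu_{12}-\nu_{23}$ and $\nu_{13}-\nu_{23}$ do not. It remains to find $(s,t)$ at which the last two differences have nonzero Jacobian with respect to $(s,t)$.

Fix a general $(z,h)$ near the point above. No element of $B_{12}$, $B_{13}$ or $B_{23}$ pairs oddly with both $a$ and $b$. So their walls cut the $(s,t)$-plane in horizontal and vertical lines, and distinct walls give distinct lines.

Choose roots $a'\in\mathcal A\setminus\{a\}$ and $b'\in\mathcal B\setminus\{b\}$. Consider a point where a wall of class $a'+v_{12}$ meets a wall of class $b'+v_{13}$. Crossing the first wall changes only the first diagonal entry of the Jacobian matrix. Crossing the second changes only the second diagonal entry. The determinant therefore has a nonzero mixed difference over the four adjacent quadrants. So it is nonzero in one of them. ∎

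**Proposition 7.3.** *For $R$ of type $2A_2+3A_1$ or $3A_2+A_1$ we have $\kappa(R)\ge2$.*

*Proof.* In the first case, add the pairs $12,34,78$ to the roots of $\mathcal A$ and $\mathcal B$. The resulting system lies in $B_{12}$, $B_{34}$ and $B_{56}$. In the second case, add $12,13,23,78$. The resulting system lies in $B_{45}$, $B_{46}$ and $B_{56}$.

In either case call the three forms $F_1,F_2,F_3$, and their radicals $v_1,v_2,v_3$. The root $a+v_1$ lies only in the first set, and $b+v_2$ lies only in the second. Their sum lies in none of the three.

By Witt's theorem we may assume that these two roots are the classes of two simple roots of $M$. At a general point of the intersection of the two hyperplanes, no other component of the three divisors is present. There $F_1/F_3$ and $F_2/F_3$ are part of a system of local coordinates. ∎

## 8. Proof of the Theorem and the Corollary

Propositions 2.2 and 6.2 prove the uniruledness assertion for $\mathcal E_H$. It follows for $\widehat{\mathcal E}_H$, which is a finite image of $\mathcal E_H$.

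Now suppose that $\Delta\subset T_{2,3,7}$ contains neither $A_4$ nor $D_4$. Let $i$ be the largest of the vertices $4,5,6,7$ that is missing from $\Delta$. The parts of $\Delta$ on the two sides of $i$ embed as follows.

| $i$ | vertices $1,\dots,i-1$ | other vertices |
|---|---|---|
| 7 | $A_3+A_2$ | $A_2+A_1$ |
| 6 | $A_3+A_1$ or $2A_2$ | $A_3$ or $A_2+A_1$ |
| 5 | $A_3$ or $A_2+A_1$ | $A_3+A_1$ |
| 4 | $A_3$ | $A_3+A_1$ |

So $\Delta$ embeds in $A_3+2A_2+A_1$ or in $2A_3+A_1$. If it does not contain $2A_3$, it embeds in the former. The subdiagrams of $A_3+2A_2+A_1$ are exactly the 26 diagrams of the Theorem.

The first four rows follow from Propositions 4.1 and 6.1. Each diagram of the fifth row embeds in $A_2+4A_1$ or in $2A_2+A_1$. That row therefore follows from Propositions 4.1, 7.1 and 7.2 by passing to finite covers. The last row follows from Propositions 4.1 and 7.3. This proves the Theorem.

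All 26 diagrams occur. Their Weyl groups are pairwise non-isomorphic, and they act faithfully on $V$ by the proof of Lemma 2.1. So they account for exactly 26 of the 87 classes.

The order of each of these groups divides $|W(A_3+2A_2+A_1)|=1728$. In the tables of [DH], only one class with this property occurs in degree at most 84, namely No. 49. Its minimal degree is 84, attained by a unique orbit of vectors.

The class $2(f_1+f_2+f_3)+f_4+\dots+f_7$ has square 84 and diagram $A_3+2A_2+A_1$, so it represents this orbit. It is not divisible by 2, so it gives a single polarized component [Kn, Thm. 1.1]. This proves the Corollary. ∎
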